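\documentclass[12pt, twoside, leqno]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\NC}{NC}
\DeclareMathOperator{\NZ}{NZ}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A short proof of a lower bound for the number of unimodular zeros of
self-reciprocal polynomials with bounded integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Littlewood asked how few zeros a sum of $N$ cosines with distinct non-negative
integer frequencies can have in a period. More generally, let $P$ be a
self-reciprocal polynomial with integer coefficients of modulus at most $M$.
Erd\'elyi proved that, for fixed $M$, it has at least
$(\log\log\log|P(1)|)^{1-o(1)}$ zeros on the unit circle, and Bedert removed one
logarithm. We give a short proof of the lower bound
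$$\frac{c\log\log|P(1)|}{1+\log M+\log\log\log|P(1)|}-1\,,$$
which contains Erd\'elyi's theorem, including its dependence on $M$. The
algebraic part of the earlier proofs is replaced by one application of
Dirichlet's approximation theorem. The only other result we quote is
Littlewood's $L_1$ conjecture, which the earlier proofs also use. A separate
supplement shows that the same idea gives $(\log N)^{1/8-o(1)}$ zeros in
Littlewood's problem.
\end{abstract}

\section{Introduction and Notation.}

Problem 22 of Littlewood's book \cite{Lit} asks for the least number of zeros in
a period of $\sum_{j=1}^N\cos(n_jt)$, where $0\le n_1<\cdots<n_N$ are integers.
The known lower bounds come from theorems on the unimodular zeros of polynomials
with restricted coefficients, and we begin with the notation for these.

For a finite set $S\subset{\mathbb Z}$ put $M=M(S):=\max\{|z|:z\in S\}$, and let
${\mathcal P}_n(S)$ consist of the polynomials $\sum_{j=0}^np_jz^j$ with all
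$p_j\in S$. Such a polynomial $P$ is self-reciprocal if $p_j=p_{n-j}$ for all
$j$. We write $\NZ(P)$ for the number of zeros of $P$ on the unit circle, with
multiplicities, and $\NZ^*(T)$ for the number of sign changes of a real
trigonometric polynomial $T$ in a period. For a trigonometric polynomial
$F(t)=\sum_mf_me^{imt}$ we put
$$\NC(F):=|\{m\in{\mathbb Z}:f_m\ne0\}|\,,\qquad
\|F\|_p:=\Big(\frac1{2\pi}\int_{-\pi}^{\pi}|F(t)|^p\,dt\Big)^{1/p}.$$
The letters $c$ and $C$, with or without subscripts, denote positive absolute
constants, and $X\ll Y$ means $X\le CY$.

Littlewood suggested that the answer to his question is close to $N$. Borwein,
Erd\'elyi, Ferguson, and Lockhart \cite{BEFL} disproved this, and examples with
$O((N\log N)^{2/3})$ zeros are given in \cite{JusSah} and \cite{Kon2}. That the
number of zeros tends to infinity with $N$ was shown independently by Erd\'elyi
\cite{Erd1} and Sahasrabudhe \cite{Sah}, the latter with the bound
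$(\log\log\log N)^{1/2-o(1)}$. Erd\'elyi then proved the following result,
Theorem 2.1 of \cite{Erd2}.

\begin{thm}
Let $S\subset{\mathbb Z}$ be finite, let $P\in{\mathcal P}_{2n}(S)$ be
self-reciprocal, and put $T(t):=P(e^{it})e^{-int}$. Then
\begin{equation}\tag{1.1}
\NZ^*(T)\ge\frac{c}{1+\log M}\cdot
\frac{\log\log\log|P(1)|}{\log\log\log\log|P(1)|}-1\,,
\end{equation}
provided that the expression on the right is defined.
\end{thm}

The best earlier bound known to us is due to Bedert \cite{Bed1}. His estimate
for the number of zeros has one logarithm fewer in both the numerator and the
denominator of the last fraction in (1.1).

The papers \cite{Sah}, \cite{Erd2}, and \cite{Bed1} all show that if $T$ has few
sign changes, then its coefficients split into few periodic blocks. To this end
$T$ is multiplied by a companion polynomial with the same sign changes. The
product is then analyzed by means of integer determinants, linear recurrences,
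cyclotomic polynomials, and estimates for Euler's function. We will need none of
these.

Like those papers, and like \cite{BorErd} before them, we use Littlewood's $L_1$
conjecture, a theorem of Konyagin \cite{Kon1} and of McGehee, Pigno, and Smith
\cite{MPS}. The following unweighted form is enough for us.

\begin{thm}
There is an absolute constant $C_0\ge1$ such that
$$\log\NC(F)\le C_0\|F\|_1$$
for every trigonometric polynomial $F(t)=\sum_mf_me^{imt}\not\equiv0$ with all
$f_m\in{\mathbb Z}$.
\end{thm}

We also use Dirichlet's theorem on simultaneous approximation, which is the
pigeonhole principle applied to $q^d+1$ points in $q^d$ boxes.

\begin{thm}
If $t_1,\ldots,t_d$ are real and $q\ge1$ is an integer, then there is an integer
$1\le k\le q^d$ such that each $kt_j$ is within $2\pi/q$ of a multiple of $2\pi$.
\end{thm}

\section{New Results.}

Our purpose is to give a short proof of Theorem 1.1. The argument yields the
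following stronger inequality.

\begin{thm}
Let $S\subset{\mathbb Z}$ be finite, let $P\in{\mathcal P}_{2n}(S)$ be
self-reciprocal with $P(1)\ne0$, and put $T(t):=P(e^{it})e^{-int}$. If
$\NZ^*(T)=2d$, then
$$\log|P(1)|\le\big(CM(d+1)\big)^{3d+2}.$$
\end{thm}

\begin{cor}
If, in addition, $|P(1)|\ge16$, then
\begin{equation}\tag{2.1}
\NZ^*(T)\ge\frac{c\log\log|P(1)|}{1+\log M+\log\log\log|P(1)|}-1\,.
\end{equation}
In particular, Theorem 1.1 holds.
\end{cor}

\begin{cor}
Let $S\subset{\mathbb Z}$ be finite. In the same ranges of $|P(1)|$, the lower
bounds (1.1) and (2.1) hold for $\NZ(P)$ whenever $P\in{\mathcal P}_n(S)$ is
self-reciprocal, with $n$ even or odd. With $T(0)$ in place of $P(1)$, they hold
for $\NZ^*(T)$ whenever $T(t)=\sum_{j=0}^np_j\cos(jt)$ with all $p_j\in S$.
\end{cor}

This contains Corollaries 2.2 and 2.3 of \cite{Erd2}. It also contains Bedert's
bound, apart from the term $-1$, which is needed for constant polynomials.

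The new idea is in Lemma 3.1. We choose the period $k$ in advance, so that
$e^{ikt}$ is close to $1$ at every sign change of $T$. Suppose that the
coefficients of $T$ fail to be $k$-periodic at $K$ places. By Theorem 1.2, the
$L_1$ norm of $T(t)|1-e^{ikt}|^2$ is at least a fixed multiple of $\log K$, up
to terms independent of $K$. By the choice of $k$, it is at most a small
multiple of $\log K$, up to such terms. This bounds $K$.

The other ingredients have precedents. The plan of first proving periodicity and
then comparing two estimates for an $L_1$ norm comes from \cite{Erd1} and
\cite{Sah}. The multiplier $|1-e^{ikt}|^2$, with a different $k$, and the
observation (3.3) occur in Lemma 3.7 of \cite{Erd2} and its proof, which build
on \cite{Sah}. The passage from Lemma 3.1 to Theorem 2.1 is a shortened form of
Section 3 of \cite{Bed1}, with Lemma 3.2 replacing the estimates for the sine
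integral given there. We assume no result from these papers.

Lemma 3.1 also leads to a bound that is polynomial in $d$. We prove this in
Section 5, which is not needed for any of the statements above.

\begin{thm}
Under the assumptions of Theorem 2.1,
$$\log|P(1)|\ll M^4(d+1)^8\log^4\big(2M(d+1)\big)\,.$$
In particular, if $N\ge3$ and $0\le n_1<\cdots<n_N$ are integers, then
$\sum_{j=1}^N\cos(n_jt)$ has at least
$c(\log N)^{1/8}(\log\log N)^{-1/2}-1$ sign changes in a period.
\end{thm}

\section{Lemmas.}

Let $P$, $T$, and $d\ge0$ be as in Theorem 2.1. Then $T(0)=P(1)$ and
$$T(t)=\sum_{m\in{\mathbb Z}}a_me^{imt}\,,\qquad
a_m=a_{-m}\in{\mathbb Z}\,,\quad|a_m|\le M\,,$$
where $a_m=0$ for $|m|>n$. Since $T$ is symmetric about both $0$ and $\pi$, its
sign changes are $\pm t_1,\ldots,\pm t_d$ with $t_j\in(0,\pi)$. Let
$$s_m:=\frac1\pi\int_0^\pi\sgn(T(t))\cos(mt)\,dt$$
be the Fourier coefficients of $\sgn T$. Clearly $s_m=s_{-m}$ and $|s_m|\le1$.
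Integration between consecutive sign changes gives
\begin{equation}\tag{3.1}
\sigma_m:=ms_m=\frac2\pi\sum_{j=1}^d\varepsilon_j\sin(mt_j)\,,
\qquad m\in{\mathbb Z}\,,
\end{equation}
where $\varepsilon_j=\pm1$ is the sign of $T$ just to the left of $t_j$. If
$F(t)=\sum_mf_me^{imt}$ is the product of $T$ and a non-negative trigonometric
polynomial, then $|F|=F\sgn T$, and so
\begin{equation}\tag{3.2}
\|F\|_1=\sum_mf_ms_m\,.
\end{equation}

\begin{lem}
There is an integer $1\le k\le(C_1M(d+1))^d$ for which
$$K:=|\{m\in{\mathbb Z}:a_{m+k}\ne a_m\}|\qquad\text{and}\qquad
G(t):=T(t)|1-e^{ikt}|^2$$
satisfy
$$\log K+\|G\|_1\ll M(d+1)\log(2k)\,.$$
\end{lem}

\noindent\textbf{Proof of Lemma 3.1.}\\
Put $\eta:=(8C_0M(d+1))^{-1}$. Theorem 1.3 with $q:=\lceil2\pi/\eta\rceil$ gives
a $k$ in the stated range such that each $kt_j$ is within $\eta$ of a multiple
of $2\pi$ (if $d=0$, then $k=1$). Put $b_m:=a_{m+k}-a_m$. Exactly $K\ge1$ of
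these integers are nonzero, and $|b_m|\le2M$. The coefficients of $G$ are the
integers $g_m=b_{m-k}-b_m$.

We first estimate $\|G\|_1$ from below. Note that
\begin{equation}\tag{3.3}
\text{if $b_m\ne0$, then one of $g_{m+k},g_{m+2k},\ldots,g_{m+2Mk}$ is nonzero.}
\end{equation}
Otherwise $b_m=b_{m+k}=\cdots=b_{m+2Mk}$, and adding these gives
$|a_{m+(2M+1)k}-a_m|\ge2M+1$, which is impossible. Hence $K\le2M\NC(G)$, and by
Theorem 1.2,
\begin{equation}\tag{3.4}
\log K\le\log(2M)+C_0\|G\|_1\,.
\end{equation}

For an estimate from above, (3.2) gives
$$\|G\|_1=\sum_m(b_{m-k}-b_m)s_m=\sum_mb_m(s_{m+k}-s_m)\,.$$
By (3.1) and the choice of $k$ we have $|\sigma_m|\le d$ and
$|\sigma_{m+k}-\sigma_m|\le d\eta$ for all $m$. So for $m\ne0,-k$,
$$|s_{m+k}-s_m|
=\Big|\frac{\sigma_{m+k}-\sigma_m}{m}
-\sigma_{m+k}\Big(\frac1m-\frac1{m+k}\Big)\Big|
\le\frac{d\eta}{|m|}+d\,\Big|\frac1m-\frac1{m+k}\Big|\,.$$
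The sum of $1/|m|$ over at most $K$ distinct nonzero integers is at most
$2(1+\log K)$. Also,
$$\sum_{m\ne0,-k}\Big|\frac1m-\frac1{m+k}\Big|\le4(1+\log k)\,,$$
since the ranges $m>0$ and $m<-k$ each telescope to $\sum_{l=1}^k1/l$, and the
range $-k<m<0$ gives $2\sum_{l=1}^{k-1}1/l$. Using $|s_{m+k}-s_m|\le2$ for
$m=0,-k$, we obtain
\begin{equation}\tag{3.5}
\begin{split}
\|G\|_1&\le2M\big(4+2d\eta(1+\log K)+4d(1+\log k)\big)\\
&\le\frac{1+\log K}{2C_0}+8M(d+1)(1+\log k)\,.
\end{split}
\end{equation}
Substitute (3.5) into (3.4) and move $\frac12\log K$ to the left. This gives the
bound for $\log K$, and then (3.5) gives the bound for $\|G\|_1$.
\qed

\begin{lem}
Let $B>0$ and $K\ge1$. Let $f_1,f_2,\ldots$ be real numbers, only finitely many
of them nonzero, with $|f_m|\le B$ and $\sum_{m\ge1}|f_{m+1}-f_m|\le BK$. Then
$$\Big|\sum_{m\ge1}f_m\frac{\sin(mx)}m\Big|\le B(6+\log K)\,,\qquad0<x<\pi\,.$$
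\end{lem}

\noindent\textbf{Proof of Lemma 3.2.}\\
The terms with $m\le1/x$ contribute at most $B$, as $|\sin(mx)|\le mx$. Those
with $1/x<m\le K/x$ contribute at most $B(1+\log K)$, as $|\sin(mx)|\le1$.
Every sum of $\sin(lx)$ over consecutive integers $l$ has modulus at most
$1/\sin(x/2)\le\pi/x$. So by Abel's inequality the sums
$r_m:=\sum_{K/x<l\le m}\sin(lx)/l$ satisfy $|r_m|\le\pi/K$. Summing by parts, we
see that the remaining terms contribute
$$\Big|\sum_{m>K/x}(f_m-f_{m+1})r_m\Big|\le\pi B\,.$$
As $2+\pi<6$, the lemma follows.
\qed

\section{Proof of the New Results.}

\noindent\textbf{Proof of Theorem 2.1.}\\
Take $k$ and $K$ from Lemma 3.1, and let
$$F(t):=T(t)\Big|\sum_{l=0}^{k-1}e^{ilt}\Big|^2=\sum_mf_me^{imt}\,,\qquad
f_m=\sum_{l=0}^{k-1}\sum_{l'=0}^{k-1}a_{m+l'-l}\,.$$
The $f_m=f_{-m}$ are integers of modulus at most $k^2M$, and their sum is
$F(0)=k^2P(1)$. Hence $\NC(F)\ge|P(1)|/M$. Moreover,
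$$\sum_m|f_{m+1}-f_m|
=\sum_m\Big|\sum_{l=0}^{k-1}(a_{m-l+k}-a_{m-l})\Big|\le2MkK\,.$$
Thus (3.2), (3.1), and Lemma 3.2 with $B:=2Mk^2$ give
$$\|F\|_1=f_0s_0+\frac4\pi\sum_{j=1}^d\varepsilon_j
\sum_{m\ge1}f_m\frac{\sin(mt_j)}m\ll Mk^2(d+1)(1+\log K)\,.$$
By Theorem 1.2 and Lemma 3.1,
$$\log|P(1)|\le\log M+C_0\|F\|_1\ll M^2(d+1)^2k^3\,.$$
Since $k\le(C_1M(d+1))^d$, the theorem follows.
\qed

\medskip
\noindent\textbf{Proof of Corollary 2.2.}\\
Put $X:=\log\log|P(1)|>1$ and $Y:=\log X$. If $d+1\ge X$, then (2.1) holds with
$c=1$. Otherwise Theorem 2.1 gives
$$X\le(3d+2)\log(CMX)\ll(2d+1)(1+\log M+Y)\,,$$
which is (2.1).

The right-hand side of (1.1) is defined when $Y>0$ and $Y\ne1$, and it is
negative when $Y<1$. If $Y>1$, then $\log Y\ge c_0$ for an absolute constant
$c_0>0$, because $|P(1)|$ is an integer. As $X=e^Y\ge Y(1+Y)/2$, we get
$$\frac{X}{1+\log M+Y}\ge\frac{Y}{2(1+\log M)}
\ge\frac{c_0}{2(1+\log M)}\cdot\frac{Y}{\log Y}\,.$$
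So (2.1) implies (1.1), and Theorem 1.1 is proved.
\qed

\medskip
\noindent\textbf{Proof of Corollary 2.3.}\\
For the first statement apply Corollary 2.2 to
$P(z^2)\in{\mathcal P}_{2n}(S\cup\{0\})$. This polynomial is self-reciprocal,
takes the value $P(1)$ at $1$, and has $2\NZ(P)$ zeros on the unit circle.

For the second, write $2T(t)=P(e^{it})e^{-int}$, where $P$ is self-reciprocal
with integer coefficients of modulus at most $2M$. Since $|T(0)|\le|P(1)|$, the
inequality of Theorem 2.1 holds with the integer $T(0)$ in place of $P(1)$ and
$2C$ in place of $C$. The proof of Corollary 2.2 uses nothing else.
\qed

\section{A Supplement: a Power of the Logarithm.}

Here we use one more classical result, Zygmund's inequality for lacunary sums.
See Theorem 8.20 in Chapter V of \cite{Zyg}, or \cite{Rud}.

\begin{thm}
If $\lambda_1,\ldots,\lambda_J$ are positive integers with
$\lambda_{j+1}\ge3\lambda_j$, and $p>2$, then
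$\|\sum_{j=1}^J\pm\cos(\lambda_jt)\|_p\ll\sqrt{pJ}$ for every choice of signs.
\end{thm}

We keep $k$, $K$, $G$, $b_m$, and $g_m$ from Lemma 3.1 and its proof, and put
$$A:=20M(d+1)kK\,,\qquad L:=M(d+1)^2\log(2M(d+1))\,.$$
By Lemma 3.1,
\begin{equation}\tag{5.1}
\log A\ll L\qquad\text{and}\qquad\|G\|_1\ll L\,.
\end{equation}
We show that $G$ has frequencies at all scales up to about $|P(1)|$. Theorem 5.1
will then limit the number of these scales.

\begin{lem}
If $u\ge A$ is an integer and $A^{10}u\le|P(1)|$, then $g_\lambda\ne0$ for some
integer $\lambda$ with $u<\lambda\le2A^{12}u$.
\end{lem}

\noindent\textbf{Proof of Lemma 5.2.}\\
By (3.3) it is enough to find an $m$ with $b_m\ne0$ and $u<m+k/2<A^{12}u$.
Suppose that there is none. Since $b_{-m-k}=-b_m$, each frequency $\mu=m+k/2$
that occurs in
$$U(t):=2T(t)\sin(kt/2)=-\sum_mb_m\sin((m+k/2)t)$$
satisfies $|\mu|\le u$ or $|\mu|\ge A^{12}u$. Also $|U|\le\sum_m|b_m|\le A$.

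Let $\delta:=2/(A^6u)$ and $0\le x\le\delta$. The modulus of
$\int_0^x\sin(\mu t)\,dt$ is at most $|\mu|\delta^2/2$ for the small frequencies
and at most $2/|\mu|$ for the large ones. In both cases it is at most
$2/(A^{12}u)$, so $|\int_0^xU(t)\,dt|\le2/(A^{11}u)$. As $\delta<\pi/k$, the
function $U$ has at most $d$ sign changes in $(0,\delta)$. Therefore
\begin{equation}\tag{5.2}
\int_0^\delta|U(t)|\,dt\le\frac{4(d+1)}{A^{11}u}\le\frac4{A^{10}u}\,.
\end{equation}

Now let
$$H(t):=T(t)\sum_{l=0}^{k-1}e^{ilt}=\sum_mh_me^{imt}\,,
\qquad\text{so that}\qquad|H(t)|=\frac{|U(t)|}{2|\sin(t/2)|}\,.$$
The $h_m$ are integers of modulus at most $kM$ with sum $kP(1)$, so at least
$|P(1)|/M$ of them are nonzero. Since $h_m-h_{m-1}=b_{m-k}$, the nonzero ones
form at most $K$ runs of consecutive terms. One run therefore has length at least
$$\frac{|P(1)|}{MK}\ge A^9u\ge y:=4A^8u\,.$$
So every residue class modulo $y$ contains an $m$ with $h_m\ne0$, and the
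largest such $m$ has $h_{m+y}=0$. Parseval's formula and (5.2) now give
\begin{align*}
y&\le\sum_m|h_{m+y}-h_m|^2
=\frac1\pi\int_0^\pi U(t)^2\,\frac{\sin^2(yt/2)}{\sin^2(t/2)}\,dt\\
&\le\frac{Ay^2}\pi\int_0^\delta|U(t)|\,dt
+\pi A^2\int_\delta^\infty\frac{dt}{t^2}
\le\Big(\frac{16}{\pi A}+\frac\pi8\Big)y\,.
\end{align*}
This is impossible, as $A\ge20$.
\qed

\medskip
The last step is a standard way of bounding the size of a lacunary or
dissociated set of frequencies in terms of an $L_1$ norm. It is used, for
example, in \cite{Bed2}.

\medskip
\noindent\textbf{Proof of Theorem 2.4.}\\
Let $J$ be the number of integers $j\ge1$ with $A^{13j+10}\le|P(1)|$. Then
$\log|P(1)|<(13J+23)\log A$, so by (5.1) it suffices to prove that $J\ll L^3$.
We may assume that $J\ge1$.

Lemma 5.2 with $u=A^{13j}$ gives positive integers $\lambda_1,\ldots,\lambda_J$
with $g_{\lambda_j}\ne0$ and $\lambda_{j+1}\ge10\lambda_j$. Put
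$$\Phi(t):=\sum_{j=1}^J\sgn(g_{\lambda_j})\cos(\lambda_jt)\,,\qquad
p:=\log A>2\,.$$
The function $G$ is even, $|G|\le4MK\le e^p$, and
$\|G\|_1\ge|g_{\lambda_1}|\ge1$. By H\"older's inequality, Theorem 5.1, and
(5.1),
$$J\le\sum_{j=1}^J|g_{\lambda_j}|
=\frac1{2\pi}\int_{-\pi}^\pi G(t)\Phi(t)\,dt
\le e\,\|G\|_1^{1-1/p}\|\Phi\|_p\ll L\sqrt{LJ}\,.$$
Hence $J\ll L^3$, as required. The statement on cosine sums is the case
$T(t)=2\sum_{j=1}^N\cos(n_jt)$, in which $S=\{0,1,2\}$ and $P(1)=2N$.
\qed

\end{document}
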